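\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subset}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Unions of scaled copies of thick Cantor sets]{Unions of scaled copies of thick Cantor sets have positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

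\begin{abstract}
We ask when a subset of the line that contains a scaled copy of a given Cantor set centered at every point must have positive Lebesgue measure. We prove that it must, for every choice of the center, for the middle-$\beta$ Cantor sets with small $\beta$ and for the sets with one missing digit in a large base. In fact, for scaling factors in $[1,2]$ the measure of a union of copies is at least a constant times the one-dimensional Hausdorff content of the set of parameters. No Fourier decay is needed.

By a Baire category argument we also show that the statement fails for the middle-half Cantor set and almost every center. The middle-third Cantor set remains undecided.
\end{abstract}

\maketitle

\section{Introduction}

A null set in $\R^n$, $n\ge2$, cannot contain a sphere around each point of a set of positive measure. This is a theorem of Stein \cite{St} for $n\ge3$, and of Bourgain \cite{Bo} and Marstrand \cite{Mar} for $n=2$. Wolff \cite{Wo} proved that a union of circles has positive measure as soon as the pairs (center, radius) form a set of Hausdorff dimension greater than $1$. An example of Talagrand \cite{Ta} shows that positive length is not enough.

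On the line, the natural substitute for the sphere is a Cantor set $S$. Must a set that contains a scaled copy of $S$ centered at every point have positive measure? \L{}aba and Pramanik \cite{LP} constructed random Cantor sets for which the answer is yes, and Shmerkin and Suomala \cite{SS} extended this to a variant of fractal percolation. M\'ath\'e found Cantor sets of every dimension in $(0,1)$ for which the answer is no, see \cite[Theorem 3.2]{Ke}. The problem for the classical self-similar sets was raised by Chang, Cs\"ornyei, H\'era and Keleti \cite{CCHK} and in \cite{Ke}, with the middle-third Cantor set as the first test case; see also \cite{La}. For the dimension of the union, Hochman \cite{Ho} obtained a nontrivial bound. The recent projection theorem of Cohen, Shmerkin, Wang and Zakharov \cite[Theorem 1.1]{CSWZ}, which builds on work of Orponen and Shmerkin \cite{OS}, implies that the dimension is $1$ for all these sets. It does not decide whether the measure is positive, and we know of no self-similar Cantor set in the literature for which positivity has been proved.

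In this paper we prove positivity for all central Cantor sets with sufficiently small gaps, and hence for all sets that contain one. The result holds at the endpoint where it fails for circles: it is enough that the parameters of the copies form a set of positive length (Theorem~\ref{t:main}).

\medskip

We now give the precise statements. As in \cite{CCHK}, a \emph{scaled copy of $S$ centered at $x$} is a set $x+rS$ with $r>0$. Replacing $S$ by $S-t$ moves the center to $t$. The \emph{middle-$\beta$ Cantor set} is obtained from $[0,1]$ by repeatedly removing the open middle part of relative length $\beta$. We write $|\cdot|$ for Lebesgue outer measure. The most familiar cases of our theorem are the following.

\begin{cor}\label{c:thick}
There are $\beta_0>0$ and $b_0$ with the following property. Let $S$ be
\begin{enumerate}
\item the middle-$\beta$ Cantor set with $0<\beta\le\beta_0$, or
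\item the set of numbers in $[0,1]$ that have a base $b$ expansion omitting a given digit, where $b\ge b_0$.
\end{enumerate}
Let $t\in\R$. If $A\su\R$ contains a scaled copy of $S-t$ centered at each point of a set $C$ with $|C|>0$, then $|A|>0$.
\end{cor}

The sets in (2) carry no probability measure whose Fourier transform tends to zero. Moreover, a single point of $S$ is of no use. If $K\su\R^2$ is purely unrectifiable and has finite positive length, then by Besicovitch's theorem $\{x+rs:(x,r)\in K\}$ is a null set for almost every $s$. We show that the union of these projections over $s\in S$ nevertheless has positive measure.

Some restriction on the gaps is necessary, even among self-similar sets.

\begin{cor}\label{c:thin}
Let $b\ge4$ be an integer and let $S$ be the middle-$(1-2/b)$ Cantor set. For almost every $t\in\R$ there is a null set that contains a scaled copy of $S-t$ centered at every point of $\R$.
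\end{cor}

We do not settle the case $b=3$, which is the example named in \cite{CCHK}. Our $\beta_0$ is very small, and the proof of Corollary~\ref{c:thin} uses that $S+S$ is a null set, which is false for $b=3$. We also prove no maximal inequality: the argument uses that the whole copy lies in $A$.

\medskip

The proof follows the union from one dyadic scale to the next. Each copy has a weight, which grows whenever the copies near it are unevenly distributed. Since $S$ has small gaps, such unevenness is barely visible in the union, and the weights more than make up for it. The only exception occurs when the endpoints of small pieces of many copies line up. But the digits of a point of $S$ move copies with different scaling factors against each other, and this makes lining up rare. We use the even digits for this purpose. The odd digits give a further gain, through an inequality that goes back to Christ \cite{Ch}, and this gain pays for the weights.

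\section{Thick Cantor sets}

We call $S\su[0,1]$ \emph{$\alpha$-central} if
$$
S=\Big\{\sum_{j\ge1}a_jd_j: a_j\in\{0,1\}\Big\},\qquad \sum_j d_j=1,\qquad 2\le d_j/d_{j+1}\le2+\alpha .
$$
For $K\su\R\times(0,\infty)$ let $A_{K,S}=\bigcup_{(x,r)\in K}(x+rS)$. We write $\cH^1_\infty$ for one-dimensional Hausdorff content. Our main result is the following.

\begin{theorem}\label{t:main}
There are absolute constants $\alpha_0,c_0>0$ such that for every $\alpha_0$-central set $S$ and every $K\su\R\times[1,2]$,
$$
|A_{K,S}|\ge c_0\,\cH^1_\infty(K).
$$
\end{theorem}

Before starting the proof we derive the first corollary.

\begin{proof}[Proof of Corollary~\ref{c:thick}]
Suppose first that $S$ is $\alpha_0$-central, which covers (1). After passing to a subset of $C$ and rescaling, we can assume that for each $x\in C$ the scaling factor $r(x)$ is in $[1,2]$. The Lipschitz map $(x,r)\mapsto x+rt$ sends $K=\{(x-r(x)t,r(x)):x\in C\}$ onto $C$. So $\cH^1_\infty(K)>0$, and $A\supset A_{K,S}$ has positive measure.

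For (2) it is enough to find a scaled and translated $\alpha_0$-central set in $S$. Call $g'$ a successor of a positive integer $g$ if $g'$ is an integer in $[2g,(2+\alpha_0)g]$. For $g\ge1/\alpha_0$, the successors of the integers in $[g,g'']$ are all the integers in $[2g,(2+\alpha_0)g'']$. Hence every large integer can be reached from $1$ by passing to successors.

Fix $m$ with $2^{-m}\le\alpha_0/8$, and for large $b$ let $P=\lfloor b/(2^m+1)\rfloor$. Put $g_j=2^{m-j}P$ for $1\le j\le m$ and $g_{m+1}=\lfloor(P-1)/2\rfloor$. Continue down to $g_n=1$, so that each term of $b,g_1,\dots,g_n$ is a successor of the next. Let $d$ be the missing digit and choose $0\le u<P$ with $u\equiv d+1\pmod P$. Since $\sum_{j>m}g_j\le P-2$, each number $u+\sum a_jg_j$ lies in $[0,b)$ and is different from $d$ modulo $P$. So the numbers $g_jb^{-h}$, $h\ge1$, generate a central set of the required kind, and a translate of it lies in $S$.
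\end{proof}

\begin{remark}
In (2), the condition $|C|>0$ cannot be replaced by $\dim C>1-\eta$ for any $\eta>0$. Let $C$ consist of the numbers whose digits vanish in the first three places of each block of $n$ places. Then $\dim C=1-3/n$. The orbits of the points of $C+S$ under multiplication by $b^n$ modulo $1$ avoid a fixed interval, so $|C+S|=0$.
\end{remark}

We fix the constants for the rest of the proof. Let
$$p=41/40,\qquad \tau=1/1000 .$$
Lemma~\ref{l:odd} below provides an absolute exponent $q\in(1,p)$, and we put $\delta=p/q-1$. Next we choose $0<\eps\le\tau/8$ so small that Lemma~\ref{l:weights} holds. Finally we choose a large number $W=2^k$ and let $\alpha=\alpha_0=W^{-2}$. The constants in $\lesssim$ and $O(\cdot)$ are absolute; in particular they do not depend on $W$. Those in $\lesssim_W$, and the constants $C_W,C'_W$, depend only on $W$.

\begin{prop}\label{p:main}
Let $\kappa$ be a probability measure with compact support $K\su[0,1)\times[1,1+1/W)$. Suppose that $\kappa(Q)\le\Gamma s$ for every dyadic square $Q$ of side $s$. Then $|A_{K,S}|\gtrsim_W1/\Gamma$.
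\end{prop}

This implies Theorem~\ref{t:main}. Indeed, let $U\supset A_{K,S}$ be open. The set of $(x,r)\in\R\times[1,2]$ with $x+rS\su U$ is Borel and contains $K$. Cut it into pieces by a grid of $1\times W^{-1}$ rectangles. The corresponding unions overlap at most $O(W)$ times. Frostman's lemma \cite[Theorem 8.8]{Mat} says that a Borel set $K'$ contains the compact support of a measure of mass $\gtrsim\cH^1_\infty(K')$ that gives each ball of radius $\rho$ mass at most $\rho$. After a translation and a rescaling, Proposition~\ref{p:main} applies to each piece of positive content, with $1/\Gamma\gtrsim\cH^1_\infty(K')$. Summing gives $|U|\gtrsim_W\cH^1_\infty(K)$.

From now on $\kappa$ is as in the proposition. Note that $\Gamma\ge1$.

\subsection{Digits}
Let $a_1,a_2,\dots$ be independent fair digits, and put
$$
T=\sum_ja_jd_j,\qquad T_i=\sum_{j\le i}a_jd_j,\qquad \ell_i=\sum_{j>i}d_j .
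$$
Then $\ell_i\le d_i$ and $2\le\ell_{i-1}/\ell_i\le2+\alpha$. Let $s_l=2^{-l}$ and $\lambda_l=Ws_l$. For $l\ge k$ let $i(l)$ be the least $i$ with $\ell_i\le\lambda_l$, so that $\ell_{i(l)}\ge\lambda_l/3$. The following lemma says that, at resolution $s_l$, a piece of $S$ of length about $\lambda_l$ looks like an interval.

\begin{lemma}\label{l:tail}
Let $l\ge k$, $s=s_l$, $\ell=\ell_{i(l)}$, $T'=T-T_{i(l)}$ and $1\le r\le1+1/W$. Then $0\le rT'\le\ell+s$, and for an interval $J$ we have:
\begin{itemize}
\item[(a)] if $|J|\le4s$, then $\PP(rT'\in J)\lesssim W^{-1}(|J|/s)^{3/4}$;
\item[(b)] if $|J|=s/2$ and $J\su[0,\ell]$, then $\PP(rT'\in J)=(1+O(1/W))s/(2\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $i=i(l)$. An interval of length at most $\ell_{i+j}$ has probability $O(2^{-j})$. We have $\ell_{i+k}\gtrsim s$, and each further step divides the length by at most $2^{4/3}$. This gives (a). Since $\sum_j|d_{i+j}-2^{-j}\ell|\lesssim\alpha\ell$, the variable $T'$ is within $O(\alpha\ell)$ of the uniform variable $\ell\sum_ja_{i+j}2^{-j}$. This gives (b), as $\alpha=W^{-2}$.
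\end{proof}

\subsection{Weights}
Let $m$ be the $r$-marginal of $\kappa$, and let $\fm$ be the product of Lebesgue measure on $[0,1)$ and $m$. Let $\cQ_l$ be the family of dyadic squares of side $s_l$ in $[0,1)\times[1,2)$. On $Q=I\times J\in\cQ_l$ put
$$f_l=\kappa(Q)/\fm(Q),\qquad m_l=m(J),$$
ignoring squares with $\fm(Q)=0$. Then $(f_l)$ is an $\fm$-martingale and $m_l\le\Gamma/f_l$. We measure the unevenness of $\kappa$ in $Q$ by
$$
H_j(Q)=\frac1{\kappa(Q)}\int_Q\big(\sqrt{f_{l+j}}-\sqrt{f_l}\big)^2d\fm\le2,\qquad
v_l^2=\sum_{j\ge1}2^{-j/2}H_j(Q)\le5\quad\text{on }Q,
$$
with $v_l=0$ if $\kappa(Q)=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:L1}
\int_Q|f_{l+j}-f_l|\,d\fm\le2\cdot2^{j/4}\int_Qv_l\,d\kappa .
\end{equation}
The weights are defined by
$$w_0=1,\qquad w_{l+1}=(1+\eps v_l^2)w_l .$$
Thus $w_l$ and $w_{l+1}$ are constant on the squares of $\cQ_l$, and $w_l\le w_{l+j}\le2^{\tau j}w_l$. We put $F_l=w_lf_l\fm$.

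\begin{lemma}\label{l:weights}
If $\eps$ is small enough, then $\sum_l\int w_l^2v_l^2m_l^\delta\,d\kappa\lesssim\Gamma^\delta$.
\end{lemma}

\begin{proof}
On $Q\in\cQ_l$ with $\kappa(Q)>0$ let $e_j=\kappa(Q)^{-1}\int_Qf_{l+j}^{1-\delta}d\fm$. This is the $\kappa$-mean of $f_{l+j}^{-\delta}$ on $Q$. The inequality $1+(1-\delta)(x-1)-x^{1-\delta}\gtrsim(\sqrt x-1)^2$, valid for $x\ge0$, gives $e_0-e_j\gtrsim e_0H_j(Q)$. Put $B_l=\sum_{j\ge0}2^{-j/2}e_j$, so that $f_l^{-\delta}\le B_l\le4f_l^{-\delta}$. The $\kappa$-mean of $B_l-B_{l+1}$ on $Q$ equals
$$
\sum_{j\ge0}2^{-j/2}(e_j-e_{j+1})=(\sqrt2-1)\sum_{j\ge1}2^{-j/2}(e_0-e_j)\ge c_1v_l^2B_l
$$
with an absolute $c_1>0$. For small $\eps$ it follows that
$$\int w_{l+1}^2B_{l+1}\,d\kappa\le\int(1-c_1v_l^2/2)\,w_l^2B_l\,d\kappa.$$
Now sum over $l$, and use $B_0\le4$ and $m_l^\delta\le\Gamma^\delta B_l$.
\end{proof}

\subsection{Densities}
For a measure $F$ on the $(x,r)$-plane, let $\Pi F$ and $Z_lF$ be the images of $F\times\PP$ under $x+rT$ and $x+rT_{i(l)}$, respectively. The measure $\nu_l=\Pi(w_l\kappa)$ is supported on $A_{K,S}\su[0,3]$. Let $G_l(y)=\nu_l(I)/s_l$, where $I$ is the dyadic interval of length $s_l$ containing $y$. Write $B(y,\rho)=[y-\rho,y+\rho]$. For $y\in[0,4]$ define
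\begin{align*}
V_l(y)&=\max_{0\le j\le l}2^{-\tau(l-j)}\lambda_j^{-1}\nu_j(B(y,10\lambda_j)),\\
X_l(y)&=\lambda_l^{-1}\,\Pi(v_l^2w_l\kappa)(B(y,10\lambda_l)),\\
N_l(y)&=\lambda_l^{-1}\sup_{|y'-y|\le2\lambda_l}Z_l(w_l\kappa)(B(y',s_l))\qquad(l\ge k).
\end{align*}
So $V_l$ is a reference density, $X_l$ records the unevenness of the copies near $y$, and $N_l$ records how many endpoints of pieces are lined up near $y$. We have $X_l\le5V_l$, $N_l\le V_l$, and
\begin{equation}\label{e:V}
V_j\le2^{\tau(l-j)}V_l\quad(j\le l),\qquad \nu_l(B(y,2^h\lambda_l))\lesssim4^h\lambda_lV_l(y)\quad(h\ge0).
\end{equation}
By Lemma~\ref{l:tail}(a) and \eqref{e:V}, if $l\ge k$ and $|y'-y|\le10\lambda_l$, then
\begin{equation}\label{e:upper}
G_{l+1}(y')\lesssim\lambda_l^{-1}Z_l(w_l\kappa)(B(y',2\lambda_l))\lesssim V_l(y).
\end{equation}
For $l\ge3k$ let $D_l=N_l$ where $N_l>W^{-1/16}V_l$, and $D_l=0$ elsewhere. For $l<3k$ let $D_l=1$ on $[0,4]$. The key fact is that lining up is rare.

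\begin{prop}\label{p:conc}
$\sum_l\int_0^4D_l^p\lesssim_W\Gamma^{p-1}$.
\end{prop}

We prove this in Section~\ref{s:conc}. First we show how it implies Proposition~\ref{p:main}.

\section{Thick Cantor sets: flatness}

In this section we show that $\nu_l$ is almost flat at scale $s_l$ wherever the $D_j$ are small. With a large constant $C_W$, put $E_j=C_W$ for $j<3k$, and
$$
E_j=W^{-1/64}\sqrt{V_jX_j}+C_WD_j\quad(j\ge3k),\qquad \Omega_l=\sum_{j\le l}2^{-3(l-j)/8}E_j .
$$

\begin{lemma}\label{l:flat}
If $y\in[0,4]$ and $J,J'\su B(y,2s_l)$ are intervals of length $s_l/2$, then
$$|\nu_l(J)-\nu_l(J')|\lesssim s_l\Omega_l(y).$$
\end{lemma}

\begin{proof}
This is trivial for $l<3k$. Fix $3k\le j\le l$ and write $s=s_j$, $\lambda=\lambda_j$, $\ell=\ell_{i(j)}$. For $u=(x,r)$ let $z=x+rT_{i(j)}$ and
\begin{gather*}
\varphi_I(u)=s^{-1}\PP(x+rT\in I),\qquad g(u)=\lambda^{-1}\PP(|z-y|\le3\lambda),\\
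g'(u)=\lambda^{-1}\PP\big(\dist(z,\{y,y-\ell\})\le6s\big)+g(u)/W .
\end{gather*}
Moving $u$ within a square of $\cQ_j$ moves $z$ by at most $2s$. Condition on $z$ and apply Lemma~\ref{l:tail}. For $u,u'$ in the same square of $\cQ_j$ that meets $K$, we get
\begin{align}
|\varphi_I(u)-\varphi_{I'}(u)|&\lesssim g'(u')&&(I,I'\su B(y,2s),\ |I|=|I'|=s/2),\label{e:a}\\
\varphi_I(u)&\lesssim(|I|/s)^{3/4}g(u')&&(I\su B(y,4s),\ |I|\le4s).\label{e:b}
\end{align}
For \eqref{e:a}, note that unless $z$ is within $4s$ of $y$ or $y-\ell$, the intervals $I-z$ and $I'-z$ both lie in $[0,\ell]$ or both miss $[0,\ell+s]$. By the Cauchy--Schwarz inequality, with everything evaluated at $y$,
$$
\int gv_jw_j\,d\kappa\lesssim R_j:=\sqrt{V_jX_j},\qquad
\int g'v_jw_j\,d\kappa\lesssim R_j':=\sqrt{(N_j+W^{-2}V_j)X_j}.
$$
We have $\sqrt{R_jR'_j}\lesssim E_j$. Indeed, if $D_j=0$ then $R_j'\lesssim W^{-1/32}R_j$, and otherwise $R_j,R'_j\lesssim V_j\le W^{1/16}D_j$.

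Now we estimate the contribution to $s_l^{-1}|\nu_l(J)-\nu_l(J')|$ of each term in
$$
w_l\kappa=F_{3k}+\sum_{3k\le j<l}(F_{j+1}-F_j)+(w_l\kappa-F_l).
$$

By \eqref{e:L1}, the total variation of $F_{j+1}-F_j$ on $Q\in\cQ_j$ is $\lesssim\int_Qv_jw_j\,d\kappa$. This measure is uniform in $x$ on dyadic intervals of length $s/2$. So $\Pi(F_{j+1}-F_j)$ has a density, whose value at $y'$ is the integral of $2\varphi_{(y'-s/2,y']}$ against the measure obtained by moving $x$ to the left endpoints of these intervals. The oscillation of this density on $B(y,2s_l)$ is $\lesssim R'_j$ by \eqref{e:a}. It is also $\lesssim2^{-3(l-j)/4}R_j$, by \eqref{e:b} applied to the symmetric difference of two such intervals. Hence it is $\lesssim2^{-3(l-j)/8}E_j$. In the same way $F_{3k}$ contributes $\lesssim_W2^{-3l/4}$.

For the last term take $j=l$ and $\varphi=\varphi_J-\varphi_{J'}$. This function is continuous, so
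$$\int\varphi\,d(w_l\kappa-F_l)=\sum_{h\ge0}\int\varphi\, w_l(f_{l+h+1}-f_{l+h})\,d\fm.$$
By \eqref{e:L1} and \eqref{e:a} the $h$-th term is $\lesssim2^{h/4}R'_l$. The function $w_l(f_{l+h+1}-f_{l+h})$ has $\fm$-mean zero on each square of $\cQ_{l+h}$. On such a square the oscillation of $\varphi$ is $\lesssim2^{-3h/4}g$, by \eqref{e:b} applied near the endpoints of $J$ and $J'$. So the $h$-th term is also $\lesssim2^{h/4}2^{-3h/4}R_l$. The geometric mean of the two bounds is $\lesssim2^{-h/8}E_l$, which is summable in $h$.
\end{proof}

Put $D_l^*=\sum_{j\le l}2^{-\tau(l-j)}D_j$. The next lemma rules out holes.

\begin{lemma}\label{l:hole}
There is $C'_W$ such that if $V_l(y)>C'_WD^*_l(y)$, then
$$
G_l(y)\gtrsim W^{-\tau}V_l(y)\qquad\text{and}\qquad\Omega_l(y)\lesssim W^{-1/64}V_l(y).
$$
\end{lemma}

\begin{proof}
Let $j$ attain the maximum in the definition of $V_l(y)$, and put
$$\bar V=\lambda_j^{-1}\nu_j(B(y,10\lambda_j))=2^{\tau(l-j)}V_l(y).$$
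If $j<3k$ then $V_l(y)\lesssim_WD_l^*(y)$, so we have $j\ge3k$ when $C'_W$ is large. For every $h\le l$ we have $V_h(y)\le2^{\tau(j-h)}\bar V$ and $D_h(y)\le2^{\tau(j-h)}\bar V/C'_W$. For large $C'_W$ this gives
$$\Omega_h(y)\lesssim W^{-1/64}2^{\tau(j-h)}\bar V\qquad(h\le l),$$
which includes the second claim.

Let $j_1=j-k-6$. The interval $J$ of length $s_{j_1}/2$ centered at $y$ contains $B(y,10\lambda_j)$, so $\nu_{j_1}(J)\ge c_2W^{-\tau}s_{j_1}\bar V$ with an absolute $c_2>0$. By Lemma~\ref{l:flat},
$$G_{j_1}(y)\ge c_2W^{-\tau}\bar V-O(\Omega_{j_1}(y)).$$
The same lemma and $\nu_{h+1}\ge\nu_h$ give $G_{h+1}(y)\ge G_h(y)-O(\Omega_h(y))$. Therefore
$$G_l(y)\ge c_2W^{-\tau}\bar V-O(W^{\tau-1/64}\bar V)\gtrsim W^{-\tau}V_l(y).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Let $M\ge1$ and $\psi(g)=Mg/(M+g)$. We show that $\int\psi(G_l)$ stays bounded below.

On a dyadic interval of length $s_l$, let $g$ be the value of $G_l$, and let $g\pm\Delta$ be the mean densities of $\nu_l$ on the two halves, with $0\le\Delta\le g$. On this interval define
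$$
L_l=\psi(g)-\frac{\psi(g+\Delta)+\psi(g-\Delta)}2=\frac{M^2\Delta^2}{(M+g)((M+g)^2-\Delta^2)}\le M^{1-p}g^p .
$$
Since $\psi$ is concave and $\nu_{l+1}=\nu_l+\eps\Pi(v_l^2w_l\kappa)$, we have
\begin{equation}\label{e:step}
\int\psi(G_{l+1})\ge\int\psi(G_l)-\int L_l+\eps P_l,\qquad P_l:=\int\psi'(G_{l+1})\,d\Pi(v_l^2w_l\kappa).
\end{equation}
Note that $\psi'$ is decreasing and that $\psi'(\theta g)\le\theta^{-2}\psi'(g)$ for $0<\theta\le1$. So \eqref{e:upper} and Fubini's theorem give
\begin{equation}\label{e:gain}
\int_0^4\psi'(V_j)X_j\lesssim P_j\qquad(j\ge3k).
\end{equation}

If $V_l(y)\le C'_WD_l^*(y)$, then $g\lesssim_WD_l^*(y)$. This follows from \eqref{e:upper} for $l\ge3k$ and is trivial for $l<3k$. So in this case $L_l(y)\lesssim_WM^{1-p}D_l^*(y)^p$.

Otherwise Lemmas~\ref{l:flat} and~\ref{l:hole} give $\Delta\le g/2$ and $\Omega_l(y)\le g$, and hence $L_l\lesssim M^2\Omega_l^2/(M+g)^3$ at $y$. Write $\Omega_l=\Omega'+\Omega''$, where $\Omega'$ collects the terms with $\sqrt{V_jX_j}$, so that $\Omega''\le C_WD_l^*$. The contribution of $\Omega''$ is at most a constant times
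$$(\Omega'')^2/(M+\Omega'')\le M^{1-p}(\Omega'')^p.$$
For $\Omega'$ we use
\begin{gather*}
\frac{M^2}{(M+g)^3}\le\frac{\psi'(g)}g\lesssim W^{3\tau}\frac{\psi'(V_l)}{V_l},\qquad
\frac{\psi'(V_l)}{V_l}V_j\le2^{3\tau(l-j)}\psi'(V_j),\\
(\Omega')^2\lesssim W^{-1/32}\sum_{3k\le j\le l}2^{-3(l-j)/8}V_jX_j .
\end{gather*}
Thus in both cases
$$
L_l\le O(W^{3\tau-1/32})\sum_{3k\le j\le l}2^{-(l-j)/4}\psi'(V_j)X_j+O_W\big(M^{1-p}(D_l^*)^p\big).
$$

Now sum \eqref{e:step} over $l<n$. By \eqref{e:gain}, the first part of the loss is absorbed by $\eps\sum_{l<n}P_l$ when $W$ is large. By Young's inequality and Proposition~\ref{p:conc}, $\sum_l\int(D_l^*)^p\lesssim_W\Gamma^{p-1}$. Since $G_0\le1$ and $\int G_0=1$, we obtain
$$
\int\psi(G_n)\ge\tfrac12-O_W\big((\Gamma/M)^{p-1}\big)\ge\tfrac14
$$
if $M$ is a large multiple of $\Gamma$, depending only on $W$. As $\psi\le M$, the set $\{G_n>0\}$ has measure at least $1/(4M)$. It lies in the closed $s_n$-neighborhood of the compact set $A_{K,S}$. Let $n\to\infty$.
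\end{proof}

\section{Thick Cantor sets: concentration}\label{s:conc}

It remains to prove Proposition~\ref{p:conc}. The odd and the even digits of $T$ play different roles, and we treat them separately.

\subsection{Odd digits}
Let $\mu_r$ be the distribution of $r\sum_{j\text{ odd}}a_jd_j$. For constant ratios, the fact that such measures improve integrability is due to Christ \cite{Ch}; see \cite{DHR} for variable ratios. We need an exponent that does not depend on $\alpha$, so we include a proof, which uses Littlewood--Paley theory as Christ's does.

\begin{lemma}\label{l:odd}
There is an absolute $q\in(1,p)$ such that $\|f*\mu_r\|_p\lesssim\|f\|_q$ for all $r\in[1,2]$, whenever $\alpha\le1/5$.
\end{lemma}

\begin{proof}
We can assume that $r=1$. Let $o_n=d_{2n-1}$ for $n\ge1$ and $o_0=4o_1$, so that $4\le o_n/o_{n+1}\le5$. Call $n\ge1$ a \emph{miss} for $\xi$ if $\dist(o_n\xi,\Z)>1/20$. If $\xi$ has $h$ misses, then $|\widehat{\mu_1}(\xi)|\le\theta^h$, where $\theta=\cos(\pi/20)$.

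Let $A_h$ be the best constant in $\|f\|_4\le A_h\|f\|_2$ for the following functions: for some $n\ge0$ and some interval $I$ with $|I|\le1/(4o_n)$, the transform $\widehat f$ vanishes outside the set of $\xi\in I$ with at most $h$ misses in $[1,n]$. Put $A_{-1}=0$. We claim that $A_h\lesssim1+A_{h-1}$.

For $0\le j\le n$ let $Y_j$ be the set of $\xi\in I$ with no miss in $(j,n]$. Its diameter is at most $1/(10o_{j+1})$. This follows by downward induction, because if $o_j|\xi-\xi'|\le1/2$ and $j$ is a miss for neither point, then $o_j|\xi-\xi'|\le1/10$. Let $j_0$ be minimal with $Y_{j_0}\ne\emptyset$, and take $\xi_0\in Y_{j_0}$. Cut $I$ into the core $|\xi-\xi_0|\le1/(10o_{j_0+1})$ and the annuli
$$1/(10o_{j+1})<|\xi-\xi_0|\le1/(10o_{j+2}),\qquad j_0\le j<n.$$
The $j$-th annulus is disjoint from $Y_j$, so its relevant points have at most $h-1$ misses in $[1,j]$. It is covered by $O(1)$ intervals of length $1/(4o_j)$. The same holds for the core with $j=j_0-1$, unless $j_0=0$, in which case the core has bounded length. So each piece of $f$ satisfies the inequality with constant $O(1+A_{h-1})$. The Littlewood--Paley inequality for lacunary intervals bounds $\|f\|_4^2$ by a constant times the sum of the squared $L^4$ norms of the pieces. This proves the claim.

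By duality, the multiplier $\widehat{\mu_1}$ restricted to the frequencies with exactly $h$ misses has norm $O(1)^{h+1}$ from $L^{4/3}$ to $L^2$. Its norm on $L^2$ is at most $\theta^h$. By interpolation its norm from $L^{q_0}$ to $L^2$ is $O(\theta^{h/2})$ for an absolute $q_0\in(1,2)$. Sum over $h$, and interpolate with the trivial bound on $L^1$.
\end{proof}

\subsection{Even digits}
The following lemma says that a crowd of copies lines up so rarely that we pay only for the copies with nearly the same scaling factor. Let $\gamma=p-1=1/40$ and $c=W^{-1/12}$.

\begin{lemma}\label{l:even}
Let $\sigma>0$ and $R=W\sigma$, let $\ell_i\le R$, and let $\Theta=\sum_{j\le i,\ j\text{ even}}a_jd_j$. Let $F$ be a finite measure on $\R\times[1,1+1/W]$ whose $r$-marginal has no atoms. For $u=(x,r)$ write $z=x+r\Theta$, and put
\begin{gather*}
\cN(y)=F\{u:|z-y|\le\sigma\},\qquad \cV(y)=\int e^{-|z-y|/R}\,dF(u),\\
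\omega(u)=\int_{|r'-r|\le R}e^{-|x'-x|/R}\,dF(x',r').
\end{gather*}
Then
$$
\E\int_{\{\cN\ge c\cV\}}\cV(y)^p\,dy\lesssim_W\sigma\int\omega^\gamma\,dF .
$$
\end{lemma}

\begin{proof}
Let $n=W^2$ and $\Lambda=24/c$. We first define a sequence of unlikely events for each copy. Then we show that at a point of concentration, many of them occur for many copies.

\smallskip
\emph{Step 1.} Fix $u=(x,r)$ with $\omega(u)>0$, which holds $F$-almost everywhere. For $d>0$ let $j(d)$ be the least $j\ge0$ with $d\ell_j\le R$, and let $\cF_d$ be the $\sigma$-algebra generated by $a_1,\dots,a_{j(d)}$. Let $\Theta_j$ be the sum of the terms of $\Theta$ of index at most $j$. For $u'=(x',r+d)$ define
$$
\phi(u')=e^{-|x'-x+d\Theta_{j(d)}|/R},\qquad
\chi(u')=\mathbf 1\big\{|x'-x+d\Theta_{j(Wd)}|\le3\sigma\big\}.
$$
These are measurable with respect to $\cF_d$ and $\cF_{Wd}$, respectively. We claim that
\begin{equation}\label{e:lucky}
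\E(\chi(u')\mid\cF_d)\lesssim W^{-1/3}\phi(u')\qquad(R\le d\le1/W).
\end{equation}
Indeed, $\chi=0$ unless $\phi\ge e^{-2}$. Since $d\ell_{j(d)}\ge R/3$, there are at least $\log_{2+\alpha}W-O(1)$ indices $j>j(d)$ with $d\ell_j\ge20\sigma$. All of them are less than $i$ and $j(Wd)$. Let $j^*$ be the last one. Different choices of the even digits give values of $\Theta_{j^*}$ that are $\ell_{j^*}$-separated, so only $O(1)$ of these values are compatible with $\chi=1$. Given $\cF_d$, each has probability $O(W^{-1/3})$. This proves \eqref{e:lucky}.

For $h\in\Z$ let $\rho_h$ be the least $\rho$ with $\int_{0<d\le\rho}\phi\,dF\ge8\Lambda n^h$, or $\infty$ if there is none. As the $r$-marginal has no atoms, $\int_{0<d\le\rho_h}\phi\,dF\le8\Lambda n^h$. Say that $h$ is \emph{marked on the right} if
$$
\int_{W\rho_{h-1}\le d\le\rho_h}\chi\,dF\ge n^h .
$$
Marking on the left is defined symmetrically, using the points with $r'<r$.

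Let $h_0$ be the least integer with $n^{h_0-1}\ge\omega(u)$. For $h\ge h_0$ we have $\rho_{h-1}\ge R$. Let $B$ be the event that some given integers less than $h$ are marked on the right. Then $B\cap\{W\rho_{h-1}\le d\le\rho_h\}\in\cF_d$, because on this event the earlier markings involve $\chi$ only at distances up to $d/W$. Markov's inequality and \eqref{e:lucky} give
$$\PP(B\text{ and $h$ is marked on the right})\le\eta\,\PP(B),\qquad \eta\lesssim\Lambda W^{-1/3}\lesssim W^{-1/4}.$$
Let $L(u)$ be the supremum of those $L\ge0$ for which at least $L/4$ of the integers in $[h_0,h_0+L)$ are marked on the same side. Since $n^\gamma\eta^{1/4}\lesssim W^{1/20-1/16}$, a union bound gives
\begin{equation}\label{e:moment}
\E\,n^{\gamma L(u)}\le\sum_{L\ge0}2\,(2n^\gamma\eta^{1/4})^L\lesssim1 .
\end{equation}

\smallskip
\emph{Step 2.} Fix the digits and a point $y$ with $\cN\ge c\cV>0$, where $\cN=\cN(y)$ and $\cV=\cV(y)$. Consider the weighted measure $e^{-|z-y|/R}F$, and let $t(u)$ be the weighted mass of $\{r'\le r\}$. The map $t$ sends the weighted measure to Lebesgue measure on $[0,\cV]$. Let $r(t)$ be the increasing quantile function, so that $r(t(u))=r$ for almost every $u$. Call $r(t_2)-r(t_1)$ the \emph{spread} of $[t_1,t_2]$. Let $\zeta$ be the image under $t$ of the restriction of $F$ to $\{|z-y|\le\sigma\}$. It has density at most $2$ and total mass at least $c\cV$.

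For an interval $P$ let $P^*$ be $P$ extended by $64\Lambda|P|$ on both sides. If $P\su[0,\cV]$ is an $n$-adic interval, call one of its $n$ children $P'$ \emph{good} if $(P')^*\su P$ and the spread of $(P')^*$ is at most $1/(2W)$ times the spread of $P$. The intervals $(P')^*$ overlap $O(\Lambda)$ times, so at most $O(\Lambda W)=O(W^{-11/12}n)$ children are not good.

Let $h_1$ be the largest integer with $100\Lambda n^{h_1}\le c\cV/50$. Call $t$ \emph{regular} if
\begin{itemize}
\item[(i)] $c\cV/50\le t\le\cV-c\cV/50$;
\item[(ii)] $\zeta(I)\ge c|I|/8$ for every interval $I\su[0,\cV]$ with endpoint $t$;
\item[(iii)] for every $L\ge1$, at least half of the $n$-adic intervals of lengths $n^{h_1-1},\dots,n^{h_1-L}$ that contain $t$ are good.
\end{itemize}
Condition (i) fails on a set of $\zeta$-measure at most $2c\cV/25$. Condition (ii) fails on a set of $\zeta$-measure at most $c\cV/4$, by the usual covering with intervals of overlap at most two. Among the points satisfying (i), condition (iii) fails on a set of $\zeta$-measure
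$$\lesssim\cV\sum_{L\ge1}2^L\,O(W^{-11/12})^{L/2}\lesssim W^{-11/24}\cV.$$
Hence the regular points have $\zeta$-measure at least $c\cV/2$.

Let $u$ satisfy $|z-y|\le\sigma$, with $t=t(u)$ regular. Let $P\ni t$ be $n$-adic of length $n^h\le n^{h_1}$, and suppose that its child $P'\ni t$ is good. We claim that $h$ is marked for $u$ on one of the two sides.

Let $D$ be the spread of $P$. By symmetry we can assume that the spread from $t$ to the right endpoint of $P$ is at least $D/2$. The function $\phi(u')$ is within a factor $e^2<8$ of the weight $e^{-|z'-y|/R}$. Since $[t,t+64\Lambda n^{h-1}]\su(P')^*$, it follows that
$$\rho_{h-1}\le D/(2W),\qquad \rho_h\ge r(t+\Lambda n^h)-r(t).$$
By (i) and (ii), $\zeta([t,t+\Lambda n^h])\ge3n^h$, and at most $2n^h$ of this mass lies in $P$. The rest comes from points $u'$ with $W\rho_{h-1}\le D/2\le d\le\rho_h$ and $|z'-z|\le2\sigma$. These points have $\chi(u')=1$, which proves the claim.

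If $h_1\ge h_0$, the claim and (iii) give $L(u)\ge h_1-h_0+1$. So in every case
$$\cV\lesssim_Wn^{h_1}\lesssim_Wn^{L(u)}\omega(u).$$
Since these points $u$ have $F$-measure at least $c\cV/2$, we conclude that
$$
\cV(y)^p\lesssim_W\int_{|z-y|\le\sigma}\big(n^{L(u)}\omega(u)\big)^\gamma\,dF(u).
$$
Integrate in $y$, take expectations and apply \eqref{e:moment}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:conc}}
The terms with $l<3k$ contribute $O_W(1)$. Fix $l\ge3k$ and write $s=s_l$, $\lambda=\lambda_l=s_{l-k}$, $i=i(l)$. Call $Q\in\cQ_l$ \emph{active} if $f_l>4f_{l-k}$ on $Q$, and let $U_l$ be the union of the active squares. Let $F^0$ be the measure that spreads the mass $\int_Qw_l\,d\kappa$ uniformly over each active square $Q$.

First we check that only the active squares matter. If $Q$ is not active, then $\int_Qw_l\,d\kappa\le4W^\tau F_{l-k}(Q)$. The measure $F_{l-k}$ is uniform in $x$ on dyadic intervals of length $\lambda$, and it gives each square of $\cQ_{l-k}$ at most the mass that $w_l\kappa$ does. So for $|y'-y|\le2\lambda$, the contribution of the other squares to $Z_l(w_l\kappa)(B(y',s))$ is
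$$
\lesssim W^\tau Z_lF_{l-k}(B(y',3s))\lesssim W^{\tau-1}Z_lF_{l-k}(B(y',2\lambda))\lesssim W^{\tau-1}\lambda V_l(y),
$$
by \eqref{e:V}. Hence, if $D_l(y)>0$, there is $y'\in B(y,2\lambda)$ with
$$Z_lF^0(B(y',3s))\ge\lambda D_l(y)/2.$$

Let $F$ be the image of $F^0\times\PP$ under the map $(x+r\sum_{j\le i,\,j\text{ odd}}a_jd_j,\ r)$. We apply Lemma~\ref{l:even} to $F$ with $\sigma=4s$ and $R=4\lambda$. For $y''\in B(y',s)$ we have $\E\,\cN(y'')\ge\lambda D_l(y)/2$, while \eqref{e:V} gives
$$\E\,\cV(y'')\lesssim\lambda V_l(y)\le W^{1/16}\lambda D_l(y).$$
Since $\cN\le2\cV$ and $c=W^{-1/12}$, at $y''$ we get
$$
\E\big(\cV\,\mathbf 1_{\{\cN\ge c\cV\}}\big)\ge\tfrac12(\E\,\cN-c\,\E\,\cV)\ge\lambda D_l(y)/8 .
$$
Apply Jensen's inequality, average over $y''$, and integrate in $y$. Lemma~\ref{l:even} gives
\begin{equation}\label{e:Dp}
\int_0^4D_l^p\lesssim_W\lambda^{1-p}\int\omega^\gamma\,dF .
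\end{equation}

For a dyadic interval $J$ of length $s$, with left endpoint $r_J$, let $h_J$ be the density of the $x$-marginal of $F^0$ restricted to $\R\times J$. Put
$$\omega_J=h_J*\mu_{r_J}*e^{-|\cdot|/R}.$$
Replacing $r\in J$ by $r_J$ and adding the odd digits after $i$ moves $x$ by $O(\lambda)$, and such a shift changes $\omega_J$ by a bounded factor. So for $r\in J$ we have $\omega(x,r)\lesssim\sum_{J'}\omega_{J'}(x)$, where $J'$ runs over the $O(W)$ intervals within distance $R$ of $J$. For the same reason,
$$\int_{\R\times J}\omega_{J'}(x)^\gamma\,dF\lesssim\lambda^{-1}\int\omega_{J'}^\gamma\,\omega_J\,dx.$$
Therefore, by Lemma~\ref{l:odd},
$$
\int\omega^\gamma\,dF\lesssim_W\lambda^{-1}\sum_J\|\omega_J\|_p^p\lesssim\lambda^{p-1}\sum_J\|h_J\|_q^p .
$$
Since $\kappa(Q)\le\Gamma s$, we have $\|h_J\|_q^q\le\Gamma^{q-1}\int_{U_l\cap(\R\times J)}w_l^q\,d\kappa$. By H\"older's inequality and \eqref{e:Dp},
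$$
\int_0^4D_l^p\lesssim_W\Gamma^{(q-1)p/q}\int_{U_l}w_l^pm_l^\delta\,d\kappa .
$$

Finally, on $U_l$ we have $f_l\le4(\sqrt{f_l}-\sqrt{f_{l-k}})^2$. So for $Q\in\cQ_{l-k}$,
$$\kappa(U_l\cap Q)\le4H_k(Q)\kappa(Q)\lesssim_W\int_Qv_{l-k}^2\,d\kappa.$$
Also $m_l\le m_{l-k}$ and $w_l^p\lesssim_Ww_{l-k}^2$. Summing over $l$ and using Lemma~\ref{l:weights}, we get the bound $O_W(\Gamma^{(q-1)p/q+\delta})=O_W(\Gamma^{p-1})$. This proves Proposition~\ref{p:conc}, and with it Theorem~\ref{t:main}. \qed

\section{Thin Cantor sets}

In this section we use the code space of \cite{CCHK}. Let $\cK$ be the set of compact $K\su[0,1]\times[1,2]$ whose projection to the first coordinate is $[0,1]$. With the Hausdorff metric this is a complete metric space. Corollary~\ref{c:thin} follows from the next theorem by taking a union of integer translates.

\begin{theorem}
Let $b\ge4$ be an integer and $S=\{(b-1)\sum_{j\ge1}a_jb^{-j}:a_j\in\{0,1\}\}$. Suppose that the sequence $(b^mt)_{m\ge0}$ is dense modulo $1$. Then $|A_{K,S-t}|=0$ for a residual set of $K\in\cK$.
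\end{theorem}

\begin{proof}
For each $\eta>0$, the set $\{K\in\cK:|A_{K,S-t}|<\eta\}$ is open, so we only need to show that it is dense. Finite unions of segments $I\times\{r\}$ with $r<2$ are dense in $\cK$. So it is enough to approximate one such segment by compact sets that project onto $I$ and give a union of arbitrarily small measure.

Given $\theta>0$, choose $m_0$ such that $\{b^mt:0\le m\le m_0\}$ is $\theta$-dense modulo $1$. For large $N$ let
$$
K=\big\{(x,r(1+b^{m-N})):x\in I,\ 0\le m\le m_0,\ \dist(b^Nx/r-b^Nt-b^mt,\Z)\le\theta\big\}.
$$
This compact set projects onto $I$, and it tends to the segment as $N\to\infty$. For $s\in S$,
$$
\frac{b^N}r\big(x+r(1+b^{m-N})(s-t)\big)=(b^Nx/r-b^Nt-b^mt)+b^Ns+b^ms .
$$
Since $bS\su S+\Z$, the set $A_{K,S-t}$ lies in the intersection of a fixed bounded interval with
$$\{y:\dist(b^Ny/r,\,S+S+\Z)\le\theta\}.$$
The set $S+S$ is covered by $3^j$ intervals of length $2b^{-j}$ for every $j$, so it is a compact null set. Hence the measure of this intersection tends to $0$ with $\theta$, uniformly in $N$.
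\end{proof}

\end{document}
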